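\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\al}{\alpha}
\newcommand{\dl}{\delta}
\newcommand{\ld}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\wt}{\widetilde}
\newcommand{\ft}{\widehat}
\newcommand{\ind}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}

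\begin{document}

\title[Unconditional well-posedness of fractional KdV]
{The dispersion threshold for unconditional well-posedness of the stochastic fractional Korteweg-de Vries equation in $L^2(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much dispersion the fractional Korteweg-de Vries equation, with linear part $\dt-D^\al\dx$, needs in order to be unconditionally well-posed in $L^2(\R)$. For $\frac54<\al\le2$ and any additive Hilbert-Schmidt noise, we prove pathwise uniqueness in $L^\infty_tL^2_x$ and global well-posedness. Even without noise, such uniqueness was known only for $\al>\frac{55}{38}$, by a work of Molinet and Zhu (2026). The proof iterates the argument of Zhou (1997), in the stochastic form due to Greco, Oh, and Tsugawa (2026), and compares two solutions in $\dot H^{-\frac12}(\R)$. We then show that $\frac54$ cannot be lowered: for $1<\al<\frac54$, the unforced equation has infinitely many solutions in $C_tL^2_x$ with the same initial data.
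\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the stochastic fractional Korteweg-de Vries equation on the real line:
\begin{align}
\begin{cases}
\dt u-D^\al\dx u+\dx(u^2)=\phi\zeta\\
u|_{t=0}=u_0.
\end{cases}
\label{eq}
\end{align}
Here $u$ is real-valued, $1<\al\le2$, $D=|\dx|$, $\zeta$ is a space-time white noise, and
\begin{align}
\phi\in\HS(L^2(\R);L^2(\R)).
\label{HS}
\end{align}
The value $\al=2$ gives the Korteweg-de Vries equation (KdV). We ask for which $\al$ solutions are unique in the whole class $C([0,T];L^2(\R))$. This property is called \emph{unconditional uniqueness} in $L^2(\R)$. It is the strongest uniqueness statement in the Sobolev scale, since $u^2$ has no classical meaning below $L^2$.

We begin with what is known when $\phi=0$. For KdV, unconditional uniqueness in $L^2$ is due to Zhou \cite{Zhou} on the line and to Babin, Ilyin, and Titi \cite{BIT} on the circle. For $\al<2$ the problem is quasilinear: Molinet, Saut, and Tzvetkov \cite{MST} showed that Picard iteration fails in every $H^s(\R)$. Herr, Ionescu, Kenig, and Koch \cite{HIKK} nevertheless proved global well-posedness in $L^2(\R)$ for $1<\al<2$, with uniqueness among limits of smooth solutions. Recently, Molinet and Zhu \cite{MZ} asked whether the uniqueness theorem for KdV survives under weaker dispersion, and proved that it does for
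\[
\tfrac{55}{38}<\al\le2 \qquad \big(\tfrac{55}{38}\approx1.447\big).
\]
To our knowledge, the range $1<\al\le\frac{55}{38}$ has remained open.

We now include the noise. Let $S(t)=e^{tD^\al\dx}$, let $W$ be the cylindrical Wiener process on $L^2(\R)$ with $\dt W=\zeta$, and set
\[
\I F(t)=\int_0^tS(t-t')F(t')dt',\qquad \Psi(t)=\int_0^tS(t-t')\phi\,dW(t').
\]
A solution to \eqref{eq} on $[0,T]$ is a function $u\in L^\infty([0,T];L^2(\R))$ such that
\begin{align}
u=\Phi-\I\dx(u^2),\qquad\text{where }\Phi(t)=S(t)u_0+\Psi(t).
\label{mild}
\end{align}
The right-hand side is continuous in $H^{-2}(\R)$, so we always take $u$ to be weakly continuous in $L^2(\R)$. For $\al=2$, well-posedness in $L^2(\R)$ was proved by de Bouard, Debussche, and Tsutsumi \cite{DDT} under an extra low-frequency condition on $\phi$. That condition was removed by Chen and Gu \cite{CG} and by Greco, Oh, and Tsugawa \cite{GOT}. The latter work also proves pathwise unconditional uniqueness; see \cite{GOSW} for the circle. We know of no $L^2$-theory for \eqref{eq} when $\al<2$ and $\phi\ne0$.

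Our main result is the following.

\begin{theorem}\label{THM:1}
Let $\frac54<\al\le2$ and assume \eqref{HS}. There is an event $\Sigma$ of probability one, depending only on $\Psi$, on which the following holds. For every $u_0\in L^2(\R)$ and $T>0$, the equation \eqref{mild} has at most one solution in $L^\infty([0,T];L^2(\R))$.
\end{theorem}

The estimates behind Theorem \ref{THM:1} also give existence and continuous dependence.

\begin{theorem}\label{THM:2}
Let $\frac54<\al\le2$ and assume \eqref{HS}. For each $u_0\in L^2(\R)$, there is an adapted solution $u$ to \eqref{eq} with paths in $C(\R_+;L^2(\R))$. If $u_0^n\to u_0$ in $L^2(\R)$, then the corresponding solutions converge to $u$ in probability in $C([0,T];L^2(\R))$ for every $T>0$.
\end{theorem}

Our strategy is taken from \cite{GOT}, which builds on \cite{Zhou}. After subtracting $\Phi$, the remainder $v=u-\Phi$ solves an equation without white noise. This equation converts the bound on $u$ in $L^\infty_tL^2_x$ into bounds on $v$ in Fourier restriction norms, at the cost of spatial derivatives. The difference of two solutions is then estimated at negative regularity, and the noise enters only through the temporal regularity of $\Phi$.

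For weak dispersion, a single use of the equation loses too many derivatives. We therefore iterate this step up to its fixed point (Proposition \ref{PROP:reg}), keeping separate track of the modulations above the largest resonance. We then measure the difference in $\dot H^{-\frac12}(\R)$. In this norm the quasilinear interaction, between low frequencies of the solutions and high frequencies of their difference, cancels exactly. Because of this cancellation, we do not need the Fourier-Lebesgue norms in time with which \cite{GOT} treats that interaction.

Several other ideas are borrowed. The combination of an energy estimate with Fourier restriction norms is due to Molinet and Vento \cite{MV}. Sum spaces, finitely many improvement steps, and the time scale $N^{-(5-\al)/3}$ appear in \cite{MZ}, where this scale is derived following \cite{KT}. Differences were measured at regularity $-\frac12$ for the Benjamin-Ono equation in \cite{BP,IT}.

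The exponent $\frac54$ has a simple meaning. A wave of frequency $N$ crosses a unit interval in time $N^{-\al}$. A force $\dx F$ with $F$ bounded in $L^\infty_tL^1_x$ needs time $N^{-(5-\al)/3}$ to change this wave by an amount of order one. When $\al<\frac54$ the second time is the shorter one, so a small $F$ can create and absorb waves before they leave. This mechanism does destroy uniqueness.

\begin{theorem}\label{THM:3}
Let $1<\al<\frac54$ and $\phi=0$. For every $u_0\in H^2(\R)$, there is $T>0$ such that \eqref{eq} has infinitely many solutions in $C([0,T];L^2(\R))$.
\end{theorem}

The proof is a convex integration in the sense of De Lellis and Sz\'ekelyhidi \cite{DS}. It uses concentrated moving building blocks and a temporal corrector, as introduced for the Navier-Stokes equations in \cite{BV,BCV}. For periodic KdV-type equations, convex integration was used in \cite{GMPR} at regularities where the nonlinearity need not be integrable. In Theorem \ref{THM:3}, by contrast, $u^2\in C_tL^1_x$.

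\begin{remark}\rm
(i) Theorems \ref{THM:1} and \ref{THM:3} identify $\frac54$ as the threshold. We do not decide the single value $\al=\frac54$.

\smallskip\noindent
(ii) The proofs of Theorems \ref{THM:1} and \ref{THM:2} use the odd symbol $p(\xi)=\xi|\xi|^\al$ only through \eqref{res} and the sizes of $p'$ and $p''$, and only when the largest frequency is large. Hence they apply to all the symbols treated in \cite{MZ}: real, odd $p\in C^1(\R)\cap C^2(\R\setminus\{0\})$ with $p'(\xi)\sim\xi^\al$ and $p''(\xi)\sim\xi^{\al-1}$ for $\xi\gg1$.
\end{remark}

\section{Notations, function spaces, and linear estimates}

\subsection{Basic notations}
We write $A\les B$ if $A\le CB$, and use $\sim$ and $\ll$ in the usual way. Put $\jb x=(1+x^2)^{1/2}$ and $p(\xi)=\xi|\xi|^\al$, so that $S(t)$ has the symbol $e^{itp(\xi)}$. The identity $p(x+y)-p(x)-p(y)=\int_0^y(p'(x+s)-p'(s))ds$, used for $x\ge y>0$, gives
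\begin{align}
|p(\xi_1)+p(\xi_2)+p(\xi_3)|\sim\min_j|\xi_j|\cdot\max_j|\xi_j|^\al\qquad\text{if }\xi_1+\xi_2+\xi_3=0.
\label{res}
\end{align}

The letters $K,M,N$ denote numbers in $2^{\mathbb Z}$. Let $f_N=P_Nf$ be the sharp projection onto $\{N\le|\xi|<2N\}$. We say that $f$ has frequency $N$ if $f=f_N$. For a fixed small $c_0>0$, set $f_{\ll N}=\sum_{K\le c_0N}f_K$ and $f_{\ges N}=f-f_{\ll N}$. We often use Bernstein's inequalities
\begin{align}
\|f_N\|_{L^\infty}\les N^{\frac12}\|f_N\|_{L^2},\qquad\|P_N(fg)\|_{L^2}\les N^{\frac12}\|f\|_{L^2}\|g\|_{L^2}.
\label{Bern}
\end{align}
We fix a real, even Schwartz function $k$ with $\int k=1$ and $\supp\ft k\subset[-1,1]$, and set $k_L=Lk(L\,\cdot)$. Implicit constants may depend on $\al$ and on a fixed time $T_0>0$.

\subsection{Function spaces}
For a function $f$ on $\R_t\times\R_x$, set
\[
\wt f(t)=S(-t)f(t),\qquad\|f\|_{X^b}=\|\wt f\|_{H^b_tL^2_x},\qquad m_f(h)=\|\wt f(\cdot+h)-\wt f\|_{L^2_{t,x}}.
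\]
Thus $X^b$ is the Fourier restriction space $X^{0,b}$. For $0<b<1$, we have
\begin{align}
\|f\|_{X^b}^2\sim\|f\|_{L^2_{t,x}}^2+\int_0^1\frac{m_f(h)^2}{h^{1+2b}}dh,\qquad m_f(h)\les h^b\|f\|_{X^b}.
\label{diff}
\end{align}
Modulations larger than $\jb N^{1+\al}$ are measured by the seminorm
\[
[f]_{N,b}=\sup\big\{h^{-b}m_f(h):0<h\le\jb N^{-1-\al}\big\}.
\]
Given $a,\kappa\ge0$ and $0<b<\frac12$, define
\begin{align*}
\|f\|_{Z_N}&=\|f\|_{L^\infty_tL^2_x}+\|f\|_{L^2_{t,x}}+\jb N^{-\frac a2}\|f\|_{X^b}+\jb N^{-\kappa}[f]_{N,b},\\
\|f\|_Z&=\sup_N\|f_N\|_{Z_N}.
\end{align*}
All these norms are invariant under complex conjugation. A Fourier multiplier in $x$ acts on each of them with norm at most the supremum of its symbol.

Define $Q_{\le L}$ by convolving $\wt f$ in time with $k_L$, and let $Q_{>L}=\mathrm{Id}-Q_{\le L}$. These operators are bounded on $Z_N$, uniformly in $L$. The space-time Fourier transform of $Q_{\le L}f$ is supported in $\{|\tau-p(\xi)|\le L\}$. Since $\|Q_{>L}f\|_{L^2_{t,x}}\le\int|k_L(h)|m_f(|h|)dh$ and $m_f$ is subadditive,
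\begin{align}
\|Q_{>L}f\|_{L^2_{t,x}}\les L^{-b}\|f\|_{Z_N}\times
\begin{cases}
\jb N^{\frac a2}&\text{for all }L>0,\\
\jb N^\kappa&\text{for }L\ges\jb N^{1+\al}.
\end{cases}
\label{Q}
\end{align}

Fix $\eta\in C_c^\infty(\R_t)$ with $\eta=1$ on $[0,T_0]$. We recall from \cite[Lemma 2.1]{GTV} that
\begin{align}
\|\eta\,\I F\|_{X^{1-\beta}}\les\|F\|_{X^{-\beta}},\qquad0\le\beta<\tfrac12.
\label{GTV}
\end{align}

\begin{lemma}\label{LEM:lin}
Let $0<T\le T_0$ and $0<b,\beta<\frac12$. Let $f=\ind_{[0,T]}\I(F_1+F_2)$ with $F_1,F_2\in L^2_{t,x}$, and put $B=\|f\|_{L^\infty_tL^2_x}$. Then, uniformly in $T$ and $N$,
\begin{align*}
\|f\|_{X^b}&\les B+B^{\frac12}\|F_1\|_{L^2_{t,x}}^{\frac12}+\|F_2\|_{X^{-\beta}},\\
[f]_{N,b}&\les B+\jb N^{-\frac{1+\al}2}\|F_1\|_{L^2_{t,x}}+\|F_2\|_{X^{-\beta}}.
\end{align*}
\end{lemma}

\begin{proof}
Let $0<h\le1$. The times $t$ for which exactly one of $t$, $t+h$ lies in $[0,T]$ contribute $O(h^{1/2}B)$ to $m_f(h)$. Those for which both do contribute at most $h\|F_1\|_{L^2_{t,x}}+m_{\eta\I F_2}(h)$. We also have $m_f(h)\les B$. By \eqref{diff} and \eqref{GTV},
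\[
m_f(h)\les\min\big(B,h\|F_1\|_{L^2_{t,x}}\big)+h^{\frac12}\big(B+\|F_2\|_{X^{-\beta}}\big).
\]
Bounding the minimum by the geometric mean gives the first claim. Bounding it by its second entry gives the second.
\end{proof}

\begin{lemma}\label{LEM:Str}
Let $\frac14<\beta<\frac12$ and $N\gg1$. Then
\[
\|f_N\|_{L^2_tL^\infty_x}\les N^{\frac{1-\al}4}\|f_N\|_{X^\beta},\qquad\|F_N\|_{X^{-\beta}}\les N^{\frac{1-\al}4}\|F\|_{L^2_tL^1_x}.
\]
\end{lemma}

\begin{proof}
Take a real $\chi\in C_c^\infty(\R\setminus\{0\})$ equal to $1$ for $1\le|\xi|\le2$. Let $U$ be the multiplier with symbol $\chi(\xi/N)\jb{\tau-p(\xi)}^{-\beta}$. The convolution kernel of $UU^*$ is
\[
G_{2\beta}(t)\int e^{ix\xi+itp(\xi)}\chi^2(\xi/N)d\xi,
\]
where $G_{2\beta}$ is a Bessel kernel, so that $|G_{2\beta}(t)|\les|t|^{2\beta-1}e^{-|t|/2}$. By van der Corput's lemma, the integral is $O((N^{\al-1}|t|)^{-1/2})$. As $\beta>\frac14$, the kernel has $L^1_tL^\infty_x$-norm $O(N^{(1-\al)/2})$. This bounds $UU^*$ from $L^2_tL^1_x$ to $L^2_tL^\infty_x$, and both estimates follow.
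\end{proof}

\subsection{Tools from stochastic analysis}
The process $\wt\Psi$ is Gaussian, and
\[
\E\|\wt\Psi(t)-\wt\Psi(t')\|_{L^2}^2=|t-t'|\,\|\phi\|_{\HS}^2.
\]
By the equivalence of Gaussian moments and Kolmogorov's criterion, the event
\begin{align}
\Sigma=\big\{\wt\Psi\in C^\gamma([0,T];L^2(\R))\text{ for all }T>0\text{ and }0<\gamma<\tfrac12\big\}
\label{Sigma}
\end{align}
has probability one. This is the event in Theorem \ref{THM:1}. In Section \ref{SEC:GWP} we also use It\^o's formula and the Burkholder-Davis-Gundy inequality in Hilbert spaces (see \cite{DZ}), relative to the completed filtration of $W$.

\section{Unconditional uniqueness in $L^2(\R)$}

Throughout this section, $\frac54<\al\le2$. The proof of Theorem \ref{THM:1} rests on the following two estimates, which we prove in Subsection \ref{SUB:multi}.

\begin{proposition}\label{PROP:multi}
Let $0\le a,\kappa\le2$ and $b=\frac12-\dl$ with $0<\dl\le\frac1{10}$. There is an absolute constant $C$ such that the following hold for $N\ges1$.

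\smallskip\noindent
{\rm(i)} If $g$ has a frequency $N'\sim N$ with $N'\ge N/2$, then
\begin{align}
\|f_{\ll N}\,g\|_{L^2_{t,x}}\les N^{\frac{a-\al}2+C\dl}\|f\|_Z\|g\|_{Z_{N'}}.
\label{bi}
\end{align}
{\rm(ii)} Let $f_j$ have frequency $N_j$, where $N_1\sim N_2\sim N$ and $N_3=K$ with $N^{-1}\les K\les N$. Then
\begin{align}
\Big|\iint f_1f_2f_3\,dxdt\Big|\les K^{-\frac12}N^{C\dl}\Big(N^{a-\al}+\jb K^\kappa N^{\frac{a+1-3\al}4}\Big)\prod_{j=1}^3\|f_j\|_{Z_{N_j}}.
\label{tri}
\end{align}
Any one of the three norms in \eqref{tri} may be replaced by the $X^b$-norm.
\end{proposition}

\subsection{Preliminary analysis}
We first show that every solution has more temporal regularity than its definition suggests. We state this for a class that also contains the approximate solutions of Section \ref{SEC:GWP}.

Fix constants $R$ and $R_\gamma$, $0<\gamma<\frac12$. Let $\cS$ be the set of functions $u$ with $\|u\|_{L^\infty_tL^2_x}\le R$ which, for some $T\le T_0$, vanish outside $[0,T]$ and satisfy
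\begin{align}
u=\Phi-\I J\dx(u^2)\quad\text{on }[0,T].
\label{class}
\end{align}
Here $J$ may be any Fourier multiplier with symbol bounded by $1$, and $\Phi$ any function with $\|\wt\Phi\|_{C^\gamma([0,T];L^2)}\le R_\gamma$ for all $\gamma$. Note that $\cS$ is stable under multiplication by $\ind_{[0,t]}$. From now on, implicit constants may depend on $\cS$.

\begin{proposition}\label{PROP:reg}
If $a>2-\al$, $\kappa>0$, and $0<b<\frac12$, then $\sup_{u\in\cS}\|u\|_Z<\infty$.
\end{proposition}

\begin{proof}
Write $u=\ind_{[0,T]}\Phi+v$. For $f=\ind_{[0,T]}\Phi_N$ we have $m_f(h)\les h^\gamma$ for every $\gamma<\frac12$. Hence $\|f\|_{X^b}+[f]_{N,b}\les1$ for every $b<\frac12$. The remainder $v$ is bounded in $L^\infty_tL^2_x$, and by \eqref{Bern},
\begin{align}
v_N=\ind_{[0,T]}\I F,\qquad F=-J\dx P_N(u^2),\qquad\|F\|_{L^2_{t,x}}\les N^{\frac32}.
\label{vN}
\end{align}
Lemma \ref{LEM:lin} with $F_2=0$ settles the frequencies $N\les1$, so let $N\gg1$.

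Let $a_*$ be the infimum of those $a\ge0$ for which, for every $b<\frac12$, the bound $\|u_N\|_{X^b}\les\jb N^{a/2}$ holds uniformly in $N$ and $u\in\cS$. Define $\kappa_*\ge0$ in the same way from the bound $[u_N]_{N,b}\les\jb N^\kappa$. We must show that $a_*\le2-\al$ and $\kappa_*=0$.

\medskip\noindent
$\bullet$ {\bf Step 1:} We claim that
\begin{align}
\kappa_*\le1-\frac\al2,\qquad a_*\le\frac{5-\al}3<\al.
\label{start}
\end{align}
The first bound follows from \eqref{vN} and Lemma \ref{LEM:lin} with $F_2=0$. It is the counterpart of the $X^{-\frac32-\eps,1}$-bound in \cite{Zhou,GOT}.

Next, let $\frac14<\beta<\frac12$. Lemma \ref{LEM:Str} and \eqref{GTV} give $\|\eta\I F\|_{X^{1-\beta}}\les N^{(5-\al)/4}$. Since $F$ is supported in $[0,T]$, we also have $\|\eta\I F\|_{X^0}\les\|v_N\|_{L^\infty_tL^2_x}\les1$. We interpolate these bounds and treat the sharp cutoff as in Lemma \ref{LEM:lin}. This gives
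\[
m_{v_N}(h)\les h^{\frac12}\big(1+\|\eta\I F\|_{X^{1/2}}\big)\les h^{\frac12}N^{\frac{5-\al}{8(1-\beta)}}.
\]
Letting $\beta\to\frac14$ yields $a_*\le\frac{5-\al}3$, which is less than $\al$ because $\al>\frac54$.

\medskip\noindent
$\bullet$ {\bf Step 2:} Set
\[
\theta(a,\kappa)=\max\Big(a+\frac12-\al,\ \kappa+\frac{a+3-3\al}4\Big),\qquad\theta_*=\theta(a_*,\kappa_*).
\]
We claim that
\begin{align}
a_*\le\max\Big(1+\frac{a_*-\al}2,\ 2\theta_*\Big),\qquad\kappa_*\le\max(0,\theta_*).
\label{boot}
\end{align}
Take $a_*<a<\al$, $\kappa_*<\kappa\le2$, and $b=\frac12-\dl$ with $\dl$ small. With these parameters, $\|u\|_Z\les1$. Since $P_N(u_{\ll N}^2)=0$, we have $F=F_1+F_2$, where
\[
F_1=-2J\dx P_N(u_{\ll N}u_{\ges N}),\qquad F_2=-J\dx P_N(u_{\ges N}^2).
\]
Only the frequencies $\frac N2,N,2N$ of $u_{\ges N}$ contribute to $F_1$. Thus \eqref{bi} gives
\[
\|F_1\|_{L^2_{t,x}}\les N^{1+\frac{a-\al}2+C\dl}.
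\]
In $F_2$, the two factors have comparable frequencies $M\ges N$. By duality and \eqref{tri},
\[
\|F_2\|_{X^{-b}}\les N^{\frac12}\sum_{M\ges N}M^{C\dl}\Big(M^{a-\al}+N^\kappa M^{\frac{a+1-3\al}4}\Big)\les N^{\theta(a,\kappa)+C\dl}.
\]
The sum converges for small $\dl$ since $a<\al<3\al-1$. Also $N^{-(1+\al)/2}\|F_1\|_{L^2_{t,x}}\les1$, since $a<2\al-1$. For every $b'<\frac12$, Lemma \ref{LEM:lin} now gives
\begin{align*}
\|v_N\|_{X^{b'}}&\les N^{\frac12(1+\frac{a-\al}2)+C\dl}+N^{\theta(a,\kappa)+C\dl},\\
[v_N]_{N,b'}&\les1+N^{\theta(a,\kappa)+C\dl}.
\end{align*}
Letting $\dl\to0$, and then $a\to a_*$ and $\kappa\to\kappa_*$, proves \eqref{boot}.

\medskip\noindent
$\bullet$ {\bf Step 3:} Suppose that $a_*>2-\al$. Then $1+\frac{a_*-\al}2<a_*$. By \eqref{start}, we also have $2a_*+1-2\al<a_*$ and
\[
2\kappa_*+\frac{a_*+3-3\al}2\le\frac{a_*+7-5\al}2<a_*,
\]
since $7-5\al<2-\al$. This contradicts \eqref{boot}. Hence $a_*\le2-\al$, and so
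\[
\theta_*\le\max\Big(\frac{5-4\al}2,\ \kappa_*+\frac{5-4\al}4\Big)<\kappa_*.
\]
The second inequality in \eqref{boot} then forces $\kappa_*=0$.
\end{proof}

\subsection{Proof of Theorem \ref{THM:1}}\label{SUB:UU}
In this subsection and in Section \ref{SEC:GWP}, we fix
\[
\eps=\frac{4\al-5}{16},\qquad a=2-\al+\eps,\qquad\kappa=\eps,\qquad b=\frac12-\dl,
\]
with $\dl$ so small that $C\dl\le\frac\eps4$. Then
\begin{align}
\theta(a,\kappa)+C\dl\le-2\eps,\qquad1+\frac{a-\al}2+C\dl\le a-\frac\eps4,\qquad a\le\frac{1+\al}2.
\label{par}
\end{align}

Let $f_j$ have frequency $N_j$, and put $K=\min N_j$ and $N=\max N_j$. Suppose that one of the $f_j$ is supported in a time interval of length $\ell\le T_0$. Then
\begin{align}
\begin{split}
\Big|\iint f_1f_2f_3\,dxdt\Big|&\les\frac{\mu_\ell(K,N)}{(KN)^{1/2}}\prod_{j=1}^3\|f_j\|_{Z_{N_j}},\\
\mu_\ell(K,N)&=\min\big(\ell^{\frac12}KN^{\frac12},\jb N^{-2\eps}\big),
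\end{split}
\label{tri2}
\end{align}
and one of the other two factors may be measured in $X^b$ instead. Indeed, the first entry of the minimum comes from \eqref{Bern} and H\"older's inequality. It is $O(\jb N^{-2\eps})$ if $N\le1$ or $K\le N^{-1}$. In the remaining case, the second entry comes from \eqref{tri} and \eqref{par}.

We have $\sum_{K\le N}\mu_{T_0}(K,N)\les\min(N^{3/2},N^{-\eps})$ for each $N$. By dominated convergence,
\begin{align}
\Gamma(\ell):=\sum_N\sum_{K\le N}\mu_\ell(K,N)<\infty\qquad\text{and}\qquad\lim_{\ell\to0}\Gamma(\ell)=0.
\label{Gamma}
\end{align}
The integral in \eqref{tri2} vanishes unless the two largest frequencies are comparable. Thus each pair $(K,N)$ accounts for $O(1)$ triples. Moreover,
\[
\sum_{K\le N}(KN)^{-\frac12}\mu_{T_0}(K,N)\les\min(N^{\frac12},N^{-\frac14}).
\]
Therefore, if $f,g,g'\in L^2_{t,x}$ are supported in $[0,T_0]$ and have finite $Z$-norms, the series
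\begin{align}
\cT(f,g,g')=\sum_{N_1,N_2,N_3}\iint f_{N_1}g_{N_2}g'_{N_3}\,dxdt
\label{T}
\end{align}
converges absolutely, with a majorant depending only on these norms. If $g'$ has bounded frequency support, then $\sum g'_{N_3}$ converges uniformly by \eqref{Bern}, and $\cT(f,g,g')=\iint fgg'$.

Fix a point of the event $\Sigma$ in \eqref{Sigma}. Let $u_1,u_2$ be two solutions on $[0,T_0]$ with the same data. Let $t_0$ be the largest time such that they agree on $[0,t_0]$, and suppose that $t_0<T_0$. For small $\ell>0$, put $T=t_0+\ell$ and
\[
z=\ind_{[0,T]}(u_1+u_2),\qquad w=\ind_{[0,T]}(u_1-u_2).
\]
Then $w$ is supported in $[t_0,T]$, and
\begin{align}
w=-\ind_{[0,T]}\I\dx(zw).
\label{w}
\end{align}
The functions $\ind_{[0,t]}u_j$, $t\le T_0$, all belong to one class $\cS$. By Proposition \ref{PROP:reg}, $\|\ind_{[0,t]}z\|_Z+\|w\|_Z\les1$, uniformly in $t$ and $\ell$. For $N\le1$, \eqref{w}, \eqref{Bern}, and Lemma \ref{LEM:lin} give $\|w_N\|_{Z_N}\les N^{3/2}$. Hence
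\[
\cA=\sup_NN^{-\frac12}\|w_N\|_{Z_N}
\]
is finite. We show that $\cA=0$ when $\ell$ is small.

\medskip\noindent
$\bullet$ {\bf Step 1:} Energy estimate.

By \eqref{w}, we have $|\ft w(t,\xi)|\les|\xi|$ and $\dt(e^{-itp(\xi)}\ft w)=-i\xi e^{-itp(\xi)}\ft{zw}$ on $[0,T]$. Let $\mathcal H$ be the multiplier with symbol $-i\sgn\xi$, and let $w_{<M}=\sum_{N<M}w_N$. For $t\le T$, we obtain
\[
\|w_{<M}(t)\|_{\dot H^{-1/2}}^2=-2\int_0^t\!\!\int zw\,\mathcal Hw_{<M}\,dxdt'=-2\cT(\ind_{[0,t]}z,w,\mathcal Hw_{<M}).
\]
Since \eqref{T} converges absolutely, we may let $M\to\infty$. Split $w=w^++w^-$ into positive and negative frequencies, so that $\mathcal Hw=-i(w^+-w^-)$. The mixed terms cancel by the symmetry of $\cT$, leaving
\[
\|w(t)\|_{\dot H^{-1/2}}^2=2i\,\cT(\ind_{[0,t]}z,w^+,w^+)-2i\,\cT(\ind_{[0,t]}z,w^-,w^-).
\]
In these two terms, $z$ carries the largest frequency $N$. The two factors $w^\pm$ thus have frequencies $\sim N$ and $K$, and the product of their norms is $O((KN)^{1/2}\cA^2)$. By \eqref{tri2},
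\begin{align}
\sup_NN^{-\frac12}\|w_N\|_{L^\infty_tL^2_x}\les\Gamma(\ell)^{\frac12}\cA.
\label{w1}
\end{align}

\medskip\noindent
$\bullet$ {\bf Step 2:} Modulation estimate.

For each $N$, write $w_N=\ind_{[0,T]}\I(F_1+F_2)$ with
\[
F_1=-\dx P_N(z_{\ll N}w),\qquad F_2=-\dx P_N(z_{\ges N}w).
\]
Only the frequencies $\frac N2,N,2N$ of $w$ contribute to $F_1$. By \eqref{Bern}, \eqref{bi}, and \eqref{par},
\begin{align}
\begin{split}
\|F_1\|_{L^2_{t,x}}&\les\Gamma_1(\ell)\jb N^aN^{\frac12}\cA,\\
\Gamma_1(\ell)&:=\sup_M\min\big(\ell^{\frac12}M^{\frac32},\jb M^{-\frac\eps4}\big),
\end{split}
\label{w2}
\end{align}
and $\Gamma_1(\ell)\to0$ as $\ell\to0$.

To estimate $F_2$, we pair it with $g\in X^b$ of frequency $N$. In a nonzero term $\iint z_{N_1}w_{N_2}\dx g$ with $N_1\ges N$, the frequency $N_1$ is comparable to the largest one. Hence $NN_2$ is comparable to the product of the smallest and the largest frequency. We also have
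\[
\|w_{N_2}\|_{Z_{N_2}}\|\dx g\|_{X^b}\les(NN_2)^{\frac12}N^{\frac12}\cA\|g\|_{X^b}.
\]
Summing \eqref{tri2} therefore gives
\begin{align}
\|F_2\|_{X^{-b}}\les\Gamma(\ell)N^{\frac12}\cA.
\label{w3}
\end{align}

\medskip
Since $a\le\frac{1+\al}2$, Lemma \ref{LEM:lin} yields
\[
\|w_N\|_{Z_N}\les\|w_N\|_{L^\infty_tL^2_x}+\jb N^{-a}\|F_1\|_{L^2_{t,x}}+\|F_2\|_{X^{-b}}.
\]
Inserting \eqref{w1}, \eqref{w2}, and \eqref{w3}, we get
\[
\cA\les\big(\Gamma(\ell)^{\frac12}+\Gamma_1(\ell)+\Gamma(\ell)\big)\cA,
\]
with a constant independent of $\ell$. Thus $\cA=0$ for small $\ell$. This contradicts the choice of $t_0$ and proves Theorem \ref{THM:1}.\qed

\subsection{Multilinear estimates}\label{SUB:multi}

\begin{proof}[Proof of Proposition \ref{PROP:multi}]
For $N\sim1$, both claims follow from \eqref{Bern}. Let $N\gg1$.

\smallskip\noindent
(i) Let $f$ have frequency $K\ll N$ and let $g$ have frequency $N'\sim N$. We first prove that
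\begin{align}
\|fg\|_{L^2_{t,x}}\les N^{\frac{a-\al}2+C\dl}\|f\|_{Z_K}\|g\|_{Z_{N'}}.
\label{bi0}
\end{align}
Put $G(t,x_1,x_2)=\wt f(t,x_1)\wt g(t,x_2)$. The characterization \eqref{diff} holds for functions with values in any Hilbert space. The product rule for differences then gives
\begin{align}
\begin{split}
\|G\|_{H^b_tL^2_{x_1,x_2}}&\les\|f\|_{X^b}\|g\|_{L^\infty_tL^2_x}+\|f\|_{L^\infty_tL^2_x}\|g\|_{X^b}\\
&\les N^{\frac a2}\|f\|_{Z_K}\|g\|_{Z_{N'}}.
\end{split}
\label{tensor}
\end{align}
Note that the loss $N^{a/2}$ occurs only once. Up to a constant, the space-time Fourier transform of $fg$ is
\[
\int_{|\xi_1|\le2K}\ft G\big(\tau-s(\xi_1),\xi_1,\xi-\xi_1\big)d\xi_1,\qquad s(\xi_1)=p(\xi_1)+p(\xi-\xi_1).
\]
It vanishes unless $|\xi|\sim N$. In that case $s$ is monotone on $[-2K,2K]$ with $|s'|\sim N^\al$, and its range has length $O(N^3)$. Hence
\[
\int_{|\xi_1|\le2K}\jb{\tau-s(\xi_1)}^{-2b}d\xi_1\les N^{-\al+6\dl}.
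\]
The Cauchy-Schwarz inequality, applied as in \cite{KPV}, gives $\|fg\|_{L^2_{t,x}}\les N^{-\frac\al2+3\dl}\|G\|_{H^b_tL^2_{x_1,x_2}}$. Together with \eqref{tensor}, this proves \eqref{bi0}.

To obtain \eqref{bi}, we sum \eqref{bi0} over the $O(\log N)$ values $N^{-2}<K\le c_0N$. By \eqref{Bern}, the frequencies $K\le N^{-2}$ contribute a factor $O(N^{-1})$, and $N^{-1}\le N^{-\al/2}$.

\smallskip\noindent
(ii) Let $f$ have a frequency $N'\sim N$. We apply Lemma \ref{LEM:Str} with $\beta=\frac14+\dl$, and interpolate $X^\beta$ between $X^0$ and $X^b$. Since $\beta/b=\frac12+O(\dl)$, we get
\begin{align}
\|f\|_{L^4_{t,x}}^2\le\|f\|_{L^\infty_tL^2_x}\|f\|_{L^2_tL^\infty_x}\les N^{\frac{a+1-\al}4+C\dl}\|f\|_{Z_{N'}}^2.
\label{L4}
\end{align}
Let $L=cKN^\al$ with $c>0$ small. Then $L\ges\jb K^{1+\al}$ and $L^{-b}\les K^{-\frac12}N^{-\frac\al2+3\dl}$. By \eqref{res}, we have $\iint\prod_jQ_{\le L}f_j=0$. Thus $\iint f_1f_2f_3$ is a sum of three terms. In each, one factor carries $Q_{>L}$, and the others carry $Q_{\le L}$ or the identity. We normalize the three norms to be $1$.

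\medskip\noindent
$\bullet$ {\bf Case 1:} $Q_{>L}$ falls on $f_3$, or $K\sim N$.

The factor carrying $Q_{>L}$ has frequency $\sim K$, and the other two have frequencies $\sim N$. The second bound in \eqref{Q} and \eqref{L4} show that the term is
\[
\les L^{-b}\jb K^\kappa N^{\frac{a+1-\al}4+C\dl}\les K^{-\frac12}\jb K^\kappa N^{\frac{a+1-3\al}4+C\dl}.
\]

\medskip\noindent
$\bullet$ {\bf Case 2:} $K\ll N$, and $Q_{>L}$ falls on $f_1$ or $f_2$.

We use the first bound in \eqref{Q} for this factor, and \eqref{bi0} for the product of the other two. The term is
\[
\les L^{-b}N^{\frac a2}N^{\frac{a-\al}2+C\dl}\les K^{-\frac12}N^{a-\al+C\dl}.
\]
This proves \eqref{tri}.

\medskip
Finally, suppose that one factor $f$ only satisfies $\|f\|_{X^b}\le1$. By \eqref{diff} and the Cauchy-Schwarz inequality in $\tau$, the function $Q_{\le N^{10}}f$ has $Z$-norm $O(N^{10\dl})$, so \eqref{tri} applies to it. The remainder has $L^2_{t,x}$-norm $O(N^{-4})$. By \eqref{Bern}, it contributes $O(K^{1/2}N^{-4})=O(K^{-1/2}N^{-\al})$.
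\end{proof}

\section{Global well-posedness in $L^2(\R)$}\label{SEC:GWP}

In this section we prove Theorem \ref{THM:2}. Let $J_n$ be the projection onto $\{|\xi|\le n\}$. Convergence in $C_w$ means weak convergence in $L^2(\R)$, uniformly on $[0,T]$.

\begin{lemma}\label{LEM:weak}
Fix a point of $\Sigma$. Let $u_0^n\to u_0$ in $L^2(\R)$, and let $J^n$ be either $J_n$ or the identity. Suppose that $\{u^n\}$ is bounded in $L^\infty([0,T];L^2(\R))$ and
\[
u^n=J^n\big(S(t)u_0^n+\Psi\big)-\I J^n\dx\big((u^n)^2\big),
\]
where $n\to\infty$ along any sequence of integers. Then $u^n$ converges in $C_w$ to a solution to \eqref{mild}.
\end{lemma}

\begin{proof}
The functions $\ind_{[0,T]}u^n$ lie in one class $\cS$, so their $Z$-norms are bounded. They are also equicontinuous in $H^{-2}(\R)$ on $[0,T]$. Hence every subsequence has a further subsequence converging in $C_w$ to some $u$.

Fix $t\le T$ and $f$ with $\ft f\in C_c^\infty(\R)$. The function $g(t')=\ind_{[0,t]}(t')S(t'-t)\dx f$ has finite $Z$-norm. For fixed frequencies, $u^n_{N_1}\to u_{N_1}$ pointwise and boundedly. Thus $u^n_{N_1}g_{N_3}$ converges strongly in $L^2_{t,x}$, while $u^n_{N_2}$ converges weakly. Dominated convergence in \eqref{T} gives
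\[
\iint(u^n)^2g=\cT(u^n,u^n,g)\longrightarrow\iint u^2g.
\]
So $u$ satisfies \eqref{mild} tested against $f$. By Theorem \ref{THM:1}, the limit does not depend on the subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:2}]
$\bullet$ {\bf Step 1:} Existence.

The equation $u^n=J_n\Phi-\I J_n\dx((u^n)^2)$ is a stochastic differential equation in $J_nL^2(\R)$. Its drift is locally Lipschitz and orthogonal to $u^n$. It\^o's formula and the Burkholder-Davis-Gundy inequality give a global adapted solution with
\begin{align}
\E\Big[\sup_{t\le T}\|u^n(t)\|_{L^2}^2\Big]\les\|u_0\|_{L^2}^2+T\|\phi\|_{\HS}^2.
\label{mom}
\end{align}
By Fatou's lemma, $r_T=\liminf_n\sup_{t\le T}\|u^n(t)\|_{L^2}$ is almost surely finite for all $T$. We apply Lemma \ref{LEM:weak} along the indices $n$ with $\sup_{t\le T}\|u^n(t)\|_{L^2}\le r_T+1$. This gives a solution on $[0,T]$. It is measurable with respect to the noise up to time $T$, because these indices are. By Theorem \ref{THM:1}, the solutions for different $T$ are restrictions of one adapted, weakly continuous global solution $u$.

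\medskip\noindent
$\bullet$ {\bf Step 2:} Continuity in time.

Let $P$ be the convolution in $x$ with $k_L$. It\^o's formula for $S(-t)Pu(t)$ gives
\begin{align}
\|Pu(t)\|_{L^2}^2=\|Pu_0\|_{L^2}^2+2\Pi_L(t)+2\int_0^t\jb{Pu,P\phi\,dW}+t\|P\phi\|_{\HS}^2,
\label{Ito}
\end{align}
where $\Pi_L(t)=\int_0^t\!\int P(u^2)\dx Pu\,dxdt'$. Since $\int(Pu)^2\dx Pu\,dx=0$, we may replace $P(u^2)$ by $P(u^2)-(Pu)^2$. We express this commutator through increments, as in \cite{CET}:
\[
\Pi_L(t)=\frac12\iint k(y)k(y')\,\cT(\Delta u,\Delta u,\dx Pu)\,dydy'.
\]
Here $u$ is cut off to $[0,t]$, and $\Delta u(x)=u(x-y/L)-u(x-y'/L)$.

The symbols of $\Delta$ and $\dx P$ are $O(\min(1,|y-y'||\xi|/L))$ and $O(\min(|\xi|,L))$. On a dyadic block with smallest frequency $K$ and largest frequency $N$, the product of the three symbols is therefore $O(\jb{y-y'}K)$, and it tends to $0$ as $L\to\infty$. By \eqref{tri2} and Proposition \ref{PROP:reg}, the block is $O(\jb{y-y'}\mu_{T_0}(K,N))$ uniformly in $L$. By \eqref{Gamma} and dominated convergence, $\Pi_L(t)\to0$ for every $t$.

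The stochastic integrals in \eqref{Ito} converge locally uniformly in probability. Hence, almost surely, for all $t\ge0$,
\begin{align}
\|u(t)\|_{L^2}^2=\|u_0\|_{L^2}^2+2\int_0^t\jb{u,\phi\,dW}+t\|\phi\|_{\HS}^2.
\label{mass}
\end{align}
So $\|u(t)\|_{L^2}$ is continuous. Together with weak continuity, this gives $u\in C(\R_+;L^2(\R))$.

\medskip\noindent
$\bullet$ {\bf Step 3:} Continuous dependence.

Now let $u^n$ be the solution with data $u^n_0\to u_0$. By \eqref{mass}, it obeys \eqref{mom} with $u_0^n$ in place of $u_0$. Set
\[
Y_n=\sup_{t\le T}\Big(|\jb{u^n(t)-u(t),u(t)}|+\|\phi^*(u^n(t)-u(t))\|_{L^2}\Big).
\]
The set $u([0,T])$ and the operator $\phi^*$ are compact. By Lemma \ref{LEM:weak}, almost surely, $Y_n\to0$ along every subsequence on which $u^n$ is bounded in $L^\infty([0,T];L^2(\R))$. With \eqref{mom}, it follows that $Y_n\to0$ in probability. Then \eqref{mass} shows that $\|u^n(t)\|_{L^2}^2\to\|u(t)\|_{L^2}^2$ uniformly on $[0,T]$, in probability. The claim follows from
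\[
\|u^n-u\|_{L^2}^2=\|u^n\|_{L^2}^2-\|u\|_{L^2}^2-2\jb{u^n-u,u}.\qedhere
\]
\end{proof}

\section{Non-uniqueness in $L^2(\R)$ below the threshold}

In this section, $1<\al<\frac54$ and $\Lambda=\dt-D^\al\dx$. A \emph{subsolution} is a pair $(u,\rho)$ of continuous real functions on $[0,T]\times\R$ with the following properties:
\begin{itemize}
\item $u\in C([0,T];L^2(\R))$ is bounded, $\rho\in C([0,T];L^1(\R))$, and $\rho(0)=0$;
\item $\Lambda u+\dx(u^2+\rho)=0$ in the mild sense;
\item $\jb x^2\rho(t,x)$ has a positive lower bound on $[t_0,T]\times\R$ for each $t_0>0$.
\end{itemize}
The next proposition trades almost all of the defect $\rho$ for oscillations in $u$.

\begin{proposition}\label{PROP:step}
Let $(u,\rho)$ be a subsolution and $\sigma>0$. There is a subsolution $(u+\dx\psi,\rho')$, with $\psi\in C_c^\infty((0,T]\times\R)$, such that
\[
\|\psi\|_{L^\infty_{t,x}}\le\sigma,\qquad\|\rho'\|_{L^\infty_tL^1_x}\le\sigma,\qquad\|\dx\psi\|_{L^\infty_tL^2_x}^2\le5\|\rho\|_{L^\infty_tL^1_x}.
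\]
\end{proposition}

We first deduce Theorem \ref{THM:3} from it.

\begin{proof}[Proof of Theorem \ref{THM:3}]
Let $\bar\rho=t\jb x^{-2}$, and consider $\Lambda\bar u+\dx(\bar u^2+\bar\rho)=0$ with $\bar u(0)=u_0$. For $t\le1$, its Galerkin approximations satisfy $\frac d{dt}\|\bar u\|_{H^2}\les1+\|\bar u\|_{H^2}^2$. The classical energy method thus gives $T>0$ and a solution $\bar u\in L^\infty([0,T];H^2)\cap C([0,T];H^1)$. The pair $(\bar u,\bar\rho)$ is a subsolution.

Given $\sigma>0$, apply Proposition \ref{PROP:step} repeatedly, with $4^{-n}\sigma$ at the $n$th step. The increments $\dx\psi_n$ are summable in $C([0,T];L^2(\R))$ and vanish at $t=0$. The defects tend to $0$ in $L^\infty_tL^1_x$. Hence
\[
u^\sigma=\bar u+\sum_{n\ge1}\dx\psi_n\in C([0,T];L^2(\R))
\]
solves \eqref{eq} with $\phi=0$. Since $\|\sum\psi_n\|_{L^\infty_{t,x}}\le\sigma$, we have $u^\sigma\to\bar u$ in distributions as $\sigma\to0$. But $\bar u$ is not a solution, because $\dx\bar\rho\ne0$. So the set $\{u^\sigma:\sigma>0\}$ is infinite.
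\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:step}]
For any real $\psi\in C_c^\infty((0,T]\times\R)$, put
\begin{align}
\rho'=\rho-\Lambda\psi-2u\dx\psi-(\dx\psi)^2.
\label{rho}
\end{align}
Then $(u+\dx\psi,\rho')$ has the first two properties of a subsolution. We must choose $\psi$ so that $\rho'$ is positive and small.

\medskip\noindent
$\bullet$ {\bf Step 1:} Parameters.

Choose a real $A\in C_c^\infty((0,T]\times\R)$ such that $A^2<\rho$ for $t>0$ and $\|\rho-A^2\|_{L^\infty_tL^1_x}\le\frac\sigma2$. To obtain $A$, cut off $\sqrt\rho$ near $t=0$ and for large $|x|$, and approximate it uniformly from below. Take $\chi\in C_c^\infty((0,T]\times\R;[0,1])$ equal to $1$ on $\supp A$, and $t_0>0$ with $\supp\chi\subset[t_0,T]\times\R$. Fix $q>0$ such that $q\|\dx(A^2)\|_{L^\infty_tL^1_x}\le\|\rho\|_{L^\infty_tL^1_x}$.

Take a real $G\in C_c^\infty((-1,1))$ with $\int G^2=1$, and $E\in C_c^\infty((-2,2);[0,1])$ with $E=1$ on $[-1,1]$. For $\ld\gg1$, define the $q$-periodic functions
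\[
g(y)=q^{\frac12}\ld^{\frac14}\sum_{n\in\mathbb Z}G\big(\ld^{\frac12}(y-nq)\big),\qquad r(y)=\ld^{\frac12}\sum_{n\in\mathbb Z}E\big(\ld^{\frac12}(y-nq)\big).
\]
The mean of $g^2$ is $1$. The mean $\bar r=q^{-1}\int E$ of $r$ does not depend on $\ld$. Let $V_1$ and $V_2$ be the primitives of $g^2-1$ and $r-\bar r$ that vanish at $0$. They are periodic, and $\|V_j^{(n)}\|_{L^\infty}\les\ld^{n/2}$ for $n\ge0$.

From now on, $g,r,V_1,V_2$ are evaluated at $y=x+p'(\ld)t$, so that they move with the group velocity. Since $\|\chi r\|_{L^\infty_tL^1_x}$ is bounded in $\ld$, we can fix $\nu>0$ such that, for all large $\ld$,
\begin{align}
\nu\bar r\chi\le\tfrac12(\rho-A^2),\qquad\nu\|\chi r\|_{L^\infty_tL^1_x}\le\tfrac\sigma4.
\label{nu}
\end{align}
With $\Theta=\ld x+p(\ld)t$, set $\psi=\psi_1+\psi_2+\psi_3$, where
\[
\psi_1=\frac{\sqrt2Ag\sin\Theta}\ld,\qquad\psi_2=\frac{A^2g^2\sin2\Theta}{p(2\ld)-2p(\ld)},\qquad\psi_3=-\frac{A^2V_1+\nu\chi V_2}{p'(\ld)}.
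\]
Here $\psi_1$ is a train of wave packets, and $\psi_2$ removes its second harmonic. The term $\psi_3$ replaces $g^2$ by its mean. It also moves a small part of the defect onto the packets, where it will dominate the errors. Clearly $\|\psi\|_{L^\infty_{t,x}}\to0$ as $\ld\to\infty$.

\medskip\noindent
$\bullet$ {\bf Step 2:} The new defect.

Let $\mathcal J$ be the set of $(t,x)\in\supp A$ with $y\in\supp g$. Then $\ind_{\mathcal J}\le\ld^{-1/2}\chi r$. We write $\mathcal E$ for any term satisfying, uniformly as $\ld\to\infty$,
\[
|\mathcal E|\le o(1)\big(\chi r+\ind_{t\ge t_0}\jb x^{-2}\big).
\]
In particular, any term $o(\ld^{1/2})\ind_{\mathcal J}$ is of this type.

We apply Lemma \ref{LEM:A}\,(ii) to $\ld^{-1/4}Ag$ with $j=1$. Since $\dt-p'(\ld)\dx$ annihilates $g$, we have $(\dt-p'(\ld)\dx)(Ag)=O(\ld^{\al+1/4})\ind_{\mathcal J}$. Hence
\[
\Lambda\psi_1=O(\ld^{\al-\frac34})\ind_{\mathcal J}+\mathcal E=\mathcal E.
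\]
This is the only place where $\al<\frac54$ is needed.

Next, we apply Lemma \ref{LEM:A}\,(ii) to $\ld^{-1/2}A^2g^2$ with $j=2$. We have $p(2\ld)-2p(\ld)\sim\ld^{1+\al}$ and $(\dt-p'(2\ld)\dx)(A^2g^2)=O(\ld^{1+\al})\ind_{\mathcal J}$. Thus
\[
\Lambda\psi_2=-A^2g^2\cos2\Theta+\mathcal E.
\]
By Lemma \ref{LEM:A}\,(i), $|D^\al\dx\psi_3|\les\ld^{\frac{1-\al}2}\ind_{t\ge t_0}\jb x^{-2}$. As $\al>1$, this gives
\[
\Lambda\psi_3=-A^2(g^2-1)-\nu\chi(r-\bar r)+\mathcal E.
\]
Finally, direct differentiation shows that
\begin{align}
\dx\psi=\sqrt2Ag\cos\Theta+O(\ld^{-\frac14})\ind_{\supp\chi}.
\label{psix}
\end{align}
Since $u$ is bounded and $Ag=O(\ld^{1/4})\ind_{\mathcal J}$, we obtain
\[
2u\dx\psi+(\dx\psi)^2=A^2g^2(1+\cos2\Theta)+\mathcal E.
\]
Inserting these four identities into \eqref{rho}, we find
\begin{align}
\rho'=\rho-A^2-\nu\bar r\chi+\nu\chi r+\mathcal E.
\label{rho2}
\end{align}

\medskip\noindent
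$\bullet$ {\bf Step 3:} Conclusion.

The function $\jb x^2(\rho-A^2)$ has a positive lower bound on $[t_1,T]\times\R$ for every $t_1>0$. By \eqref{nu} and \eqref{rho2}, for large $\ld$,
\[
\tfrac14(\rho-A^2)\le\rho'\le\rho-A^2+\nu\chi r+|\mathcal E|.
\]
The lower bound shows that $(u+\dx\psi,\rho')$ is a subsolution. The upper bound gives $\|\rho'\|_{L^\infty_tL^1_x}\le\frac34\sigma+o(1)$. Moreover,
\[
\|Ag(t)\|_{L^2}^2=\int G(s)^2\,q\sum_{n\in\mathbb Z}A^2\big(t,nq+\ld^{-\frac12}s-p'(\ld)t\big)ds.
\]
Each Riemann sum here is at most $\|A(t)\|_{L^2}^2+q\|\dx(A^2)(t)\|_{L^1}\le2\|\rho\|_{L^\infty_tL^1_x}$. By \eqref{psix}, $\|\dx\psi\|_{L^\infty_tL^2_x}^2\le4\|\rho\|_{L^\infty_tL^1_x}+o(1)$. Taking $\ld$ large completes the proof.
\end{proof}

\appendix

\section{The dispersion operator on wave packets}

The following pointwise bounds control the tails produced by the nonlocal operator $D^\al\dx$.

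\begin{lemma}\label{LEM:A}
Let $1<\al<2$ and $\ld\ge1$. Let $f=f_\ld$ be supported in a fixed compact interval $I$, with $\|f^{(n)}\|_{L^\infty}\les\ld^{n/2}$ for $0\le n\le12$.

\smallskip\noindent
{\rm(i)} We have $|D^\al\dx f(x)|\les\ld^{\frac{1+\al}2}\jb x^{-2}$.

\smallskip\noindent
{\rm(ii)} For $j=1,2$, we have
\[
\big|e^{-ij\ld x}D^\al\dx(e^{ij\ld x}f)-ip(j\ld)f-p'(j\ld)f'\big|\les\ld^\al\ind_{\supp f}+\ld^{-1}\jb x^{-2}.
\]
\end{lemma}

\begin{proof}
Away from the origin, the kernel of $D^\al\dx$ is a multiple of $\sgn(x)|x|^{-2-\al}$. If $x$ is at distance at least $1$ from $I$, this gives (i) directly, and it gives (ii) after two integrations by parts. For the remaining $x$, we may ignore the weight $\jb x^{-2}$.

The smooth Littlewood-Paley piece of $D^\al\dx f$ at frequency $N$ is bounded by a multiple of $N^{1+\al}\min(1,\ld^{3/2}N^{-3})$. Summing over $N$ gives (i).

For (ii), we use
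\[
\Big|p(j\ld+\xi)-\sum_{n=0}^9\frac{p^{(n)}(j\ld)}{n!}\xi^n\Big|\les\ld^{\al-9}|\xi|^{10},\qquad\xi\in\R.
\]
For $|\xi|\le\frac\ld2$ this is Taylor's theorem, and otherwise each term on the left obeys the bound. The terms $n=0,1$ are those subtracted in (ii). The terms with $2\le n\le9$ are supported in $\supp f$ and have size $O(\ld^{1+\al-n/2})=O(\ld^\al)$. The remainder is bounded by a multiple of
\[
\ld^{\al-9}\|\xi^{10}\ft f\|_{L^1}\les\ld^{\al-9}\|f\|_{W^{12,1}}\les\ld^{\al-3}\le\ld^{-1}.\qedhere
\]
\end{proof}

\end{document}
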